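# Lifting Lower Bounds from Symmetric to General Algebraic Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Exponential lower bounds are known for algebraic circuits that respect the row and column symmetries of an $n\times n$ matrix of variables. We determine what such bounds imply for circuits without symmetry.

We prove that every matrix-symmetric family of degree at most $(1-\varepsilon)n$ whose symmetric circuits need exponentially large orbits is $\mathsf{VNP}$-hard. Valiant's conjecture is therefore equivalent to a symmetrisation theorem for these polynomials. In constant depth and degree $n^{1-\varepsilon}$, the lifting is unconditional: a super-polynomial symmetric lower bound at support depth $2\Delta+1$ implies a super-polynomial lower bound for general circuits of product depth $\Delta$, and $\mathsf{VAC}^0$ is contained in $\mathsf{symVAC}^0$.

These results come from one reduction. From an arbitrary linear combination of homomorphism polynomials, it extracts any connected bounded-degree minor of any of the patterns, at a cost independent of the number of terms. A variant shows that every graph motif parameter of polynomially large Weisfeiler–Leman dimension is $\#\mathsf P$-hard under non-uniform reductions.

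## 1 Introduction

Valiant's conjecture $\mathsf{VP}\ne\mathsf{VNP}$ says that the permanent has no algebraic circuits of polynomial size [Val79a]. Its analogue for symmetric circuits is a theorem. A polynomial in the entries of a matrix is *matrix-symmetric* if it is unchanged by permuting the rows and, independently, the columns. A circuit is matrix-symmetric if each such permutation extends to an automorphism of the circuit. Its *orbit size* is the size of its largest orbit of gates.

Dawar and Wilsenach [DW20] proved that the permanent needs exponential orbit size. Later work [DPS26, DwPS26] characterised polynomial orbit size by homomorphism polynomials and separated the classes $\mathsf{symVF}$, $\mathsf{symVBP}$ and $\mathsf{symVP}$. Dawar, Dwivedi, Pago and Seppelt [DDPS26] added bounded-depth classes and proved a strict hierarchy inside $\mathsf{symVAC}^0$.

The central question about this programme is whether its lower bounds carry over to general circuits. There is reason for doubt. A symmetric lower bound typically detects one complicated pattern in a linear combination of exponentially many. A general circuit might exploit cancellations between the terms, as circuits for the determinant do. We show that, for a wide range of polynomials, no choice of coefficients helps.

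### 1.1 Results

The *volume* of a polynomial is the largest number of rows, or of columns, met by one of its monomials. It is at most the degree. Our main result turns every exponential orbit-size bound below volume $(1-\varepsilon)n$ into a hardness result.

**Theorem 1.1.** *Let $\varepsilon,\delta>0$. Let $(p_n)$ be a $p$-family of matrix-symmetric polynomials such that, for all large $n$, the volume of $p_n$ is at most $(1-\varepsilon)n$ and every matrix-symmetric circuit for $p_n$ has orbit size at least $2^{n^\delta}$. Then $(p_n)$ is $\mathsf{VNP}$-hard.*

*Moreover, $\mathsf{VP}\neq\mathsf{VNP}$ if, and only if, no such family lies in $\mathsf{VP}$, for any $\varepsilon,\delta>0$.*

One consequence concerns the permanent itself. Unless $\mathsf{VP}=\mathsf{VNP}$, it is not a linear combination *of any length* of matrix-symmetric polynomials with small general circuits (Corollary 4.4).

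Call a $p$-family of matrix-symmetric polynomials *sublinear* if its volume is at most $n^{1-\varepsilon}$ for some $\varepsilon>0$ and all large $n$. For such families, constant-depth lower bounds lift without any hypothesis.

**Theorem 1.2.** *Let $\Delta\ge1$, and let $(p_n)$ be a sublinear family with general circuits of polynomial size and product depth $\Delta$.*

1. *$(p_n)\in\mathsf{symVAC}^0_h$, where $h=2^{O(\Delta)}$ depends only on $\Delta$.*
2. *There is a constant $c$ such that, for infinitely many $n$, the polynomial $p_n$ has a matrix-symmetric circuit of support depth $\le 2\Delta+1$ and orbit size $\le n^c$.*

Thus any lower bound $n^{\omega(1)}$ on the orbit size at support depth $2\Delta+1$ rules out general circuits of polynomial size and product depth $\Delta$.

For the three main classes, we identify exactly what lifting requires. For a graph $S$, the *colourful homomorphism polynomial* is
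$$\operatorname{col}_{S,D}=\sum_{h\colon V(S)\to[D]}\ \prod_{e=bb'\in E(S)}y^e_{h(b),h(b')}.$$

| Model | General class | Symmetric class | Graph parameter | Test graph $O_k$ |
|---|---|---|---|---|
| formulas | $\mathsf{VF}$ | $\mathsf{symVF}$ | treedepth | path on $k$ vertices |
| branching programs | $\mathsf{VBP}$ | $\mathsf{symVBP}$ | pathwidth | complete binary tree of depth $k$ |
| circuits | $\mathsf{VP}$ | $\mathsf{symVP}$ | treewidth | $k\times k$ grid |

**Theorem 1.3.** *For each row of the table, the following are equivalent.*

1. *Every sublinear family in the general class lies in the symmetric class.*
2. *For every $c$ there is $k\ge2$ such that, for all large $D$, the polynomial $\operatorname{col}_{O_k,D}$ needs size greater than $D^c$ in the general model.*

For circuits, the second condition is an almost-everywhere form of the hypothesis $\mathsf{VFPT}\ne\mathsf{VW}[1]$ of [BE19].

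**Graph motif parameters.** The method also applies to Boolean computation. A *motif parameter of order $s$* is a function $\sum_F\alpha_F\hom(F,\cdot)$ on simple graphs, where $\alpha_F\in\mathbb Q$ and $F$ ranges over non-isomorphic simple graphs with at most $s$ vertices.

**Theorem 1.4.** *Let $\delta>0$. For all large $s$, let $f_s$ be a motif parameter of order $s$ that separates two graphs not distinguished by the $\lceil s^\delta\rceil$-dimensional Weisfeiler–Leman algorithm. If $f_s$ has Boolean circuits of size polynomial in $s$ and the size of the input graph, then $\#\mathsf P\subseteq\mathsf{FP}/\mathrm{poly}$.*

**Comparison with earlier work.** Curticapean, Dell and Marx [CDM17] showed that a linear combination of homomorphism counts is as hard as its hardest term. Their reduction is not polynomial in the size of the patterns. Curticapean [Cur24] used the Cai–Fürer–Immerman construction [CFI92] to obtain a polynomial reduction for patterns of bounded degree and, under additional conditions, for their supergraphs.

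The closest work is by Dwivedi, Pago and Seppelt [DwPS26]. They proved that a single homomorphism polynomial of treewidth $n^{\delta}$ is $\mathsf{VNP}$-complete, and that $\mathsf{VP}$ and $\mathsf{symVP}$ agree on single homomorphism polynomials unless $\mathsf{VFPT}=\mathsf{VW}[1]$. They also treat certain linear combinations. Their results for a single pattern need no volume bound. To our knowledge, no earlier result covers linear combinations with an unrestricted number of patterns of unrestricted shape, which is what a statement about all matrix-symmetric polynomials requires.

Theorem 1.2 has a Boolean forerunner in Rossman's use of $\mathsf{AC}^0$ lower bounds to prove a homomorphism preservation theorem [Ros17].

**The volume bound.** A polynomial of volume at most $n-2$ that is invariant under even row and column permutations is already matrix-symmetric. So Theorem 1.1 also holds for the group $\mathbf{Alt}_n\times\mathbf{Alt}_n$. For this group, it cannot extend to volume $n$ unless $\mathsf{VP}=\mathsf{VNP}$, because the determinant is exponentially hard for the corresponding symmetric circuits [DW22].

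### 1.2 Techniques

Suppose that $S$ is a minor of one pattern in the expansion of $p$. We substitute a blow-up of a pattern into $p$ and recover $\operatorname{col}_{S,D}$. We never isolate an individual pattern.

**Parity.** We want the part of the result that uses each edge of $S$ exactly once. Inclusion–exclusion would need $2^{|E(S)|}$ evaluations. Following [Cur24], we build the symmetries of a Cai–Fürer–Immerman graph into the substitution. They force the numbers of uses of all edges to have the same parity. The desired part is then the lowest-order odd part, which univariate interpolation finds. Branch sets are represented by matchings, as in [DDPS26].

**Non-vanishing.** After this filtering, *every* pattern contributes a scalar multiple of the same polynomial $\operatorname{col}_{S,D}$. It remains to ensure that the scalars do not sum to zero. We give the other edges generic weights and use an extremal pattern to exhibit one monomial in these weights that cannot cancel. This monomial is needed only in the proof, so the reduction does not pay for extracting it.

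### 1.3 Future work

Our results concern orbit size, as do the symmetric classes of [DwPS26, DDPS26]. We do not know whether, in the same range, a small general circuit yields a symmetric circuit of small total size. It also remains open whether the second assertion of Theorem 1.2 holds for all large $n$, and whether its factor $2$ can be removed.

## 2 Preliminaries

The field $\mathbb K$ has characteristic zero. Matrix-symmetric polynomials lie in $\mathbb K[x_{ij}:i,j\in[n]]$.

### 2.1 Circuits and polynomial families

General circuits have unbounded fan-in, and their sum gates may take linear combinations. The *size* counts gates and wires. The *product depth* is the largest number of product gates on a path. A *$p$-family* has polynomially bounded degree and number of variables.

An *affine projection* of a polynomial replaces its variables by affine forms. We call $(p_n)$ *$\mathsf{VNP}$-hard* if, for every $m$, the permanent $\operatorname{perm}_m$ is a linear combination of $m^{O(1)}$ affine projections of some $p_n$ with $n\le m^{O(1)}$. If such a family lies in $\mathsf{VP}$, then $\mathsf{VP}=\mathsf{VNP}$ [Val79a].

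### 2.2 Homomorphism polynomials and symmetric circuits

A *pattern* is a bipartite multigraph with a left and a right side and no isolated vertices. Patterns are taken up to side-preserving isomorphism. We put
$$\hom_{F,n}=\sum_{h\colon V(F)\to[n]}\ \prod_{uw\in E(F)}x_{h(u),h(w)},$$
where $u$ denotes the left endpoint. Isolated vertices would only contribute a scalar factor.

The *$h$-forestwidth* $\operatorname{fw}_h(F)$ is the least width of a rooted tree decomposition of depth at most $h$ with an empty root bag. *Support depth* is a variant of circuit depth defined in [DDPS26, §2.3]. The class $\mathsf{symVAC}^0_h$ consists of the families with matrix-symmetric circuits of polynomial orbit size and support depth at most $h$, and $\mathsf{symVAC}^0$ is the union of these classes. We use symmetric circuits only through the following theorem.

**Theorem 2.1** ([DDPS26, Theorems 2.6, 2.9, 3.5 and 6.3], building on [DPS26, DwPS26]). *Let $k\ge2$.*

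1. *If $n\ge2k+1$, every linear combination of polynomials $\hom_{F,n}$ with $\operatorname{fw}_h(F)<k$ has a matrix-symmetric circuit of support depth $\le h$ and orbit size $\le n^k$. In particular, treewidth $<k$ gives orbit size $\le n^k$.*
2. *If $n\ge\max\{20,3k+1\}$, every matrix-symmetric circuit of orbit size $<\binom n{k+1}$ computes a linear combination of polynomials $\hom_{F,n}$ of treewidth $<k$.*
3. *A family is in $\mathsf{symVF}$, $\mathsf{symVBP}$ or $\mathsf{symVP}$ if, and only if, for all large $n$ it is a linear combination of polynomials $\hom_{F,n}$ of bounded treedepth, pathwidth or treewidth, respectively.*

Let $F$ have at most $n$ vertices on each side, and let $\operatorname{inj}_{F,n}$ be the subsum of $\hom_{F,n}$ over the maps that are injective on each side. This is a positive multiple of the sum of one orbit of monomials, and each orbit arises from exactly one $F$. Möbius inversion gives
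$$\operatorname{inj}_{F,n}=\sum_\pi\mu(\pi)\hom_{F/\pi,n}.\tag{1}$$
Here $\pi$ ranges over the side-respecting partitions of $V(F)$, and the quotient $F/\pi$ keeps all edges. The integer $\mu(\pi)$ is non-zero, has sign $(-1)^{|V(F)|-|\pi|}$, and equals $1$ for the discrete partition.

The system (1) is unitriangular. So every matrix-symmetric $p$ has a unique expansion $p=\sum_F\alpha_F\hom_{F,n}$ over patterns with at most $n$ vertices on each side. We say that $F$ *occurs* in $p$ if $\alpha_F\ne0$.

**Observation 2.2.** *If $p$ has volume $v$, every pattern occurring in $p$ has at most $v$ vertices on each side. If $\deg p\le n$, every expression of $p$ as a linear combination of homomorphism polynomials uses every pattern occurring in $p$.*

*Proof.* The first assertion follows from (1). For the second, the terms of degree above $\deg p$ sum to zero and can be discarded. The remaining patterns have at most $n$ edges, hence at most $n$ vertices on each side, so uniqueness applies. ∎

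### 2.3 Minors

Throughout, $S$ is a connected simple graph with at least one edge. For $b\in V(S)$, let $E(b)$ be the set of edges at $b$, and put
$$Z_b=\Bigl\{g\in\mathbb F_2^{E(b)}:\sum_{e\in E(b)} g(e)=0\Bigr\}.$$

An *$S$-model* in $F$ consists of disjoint trees $R_b\subseteq F$ for $b\in V(S)$ and, for each edge $e=bb'$ of $S$, an edge $e^*$ of $F$ joining $R_b$ to $R_{b'}$. The edges $e^*$ are the *links*. The *size* of the model is its number of vertices. A model exists exactly when $S$ is a minor of $F$.

We use the grid theorem in the following form: there is a constant $C_0$ such that treewidth at least $C_0g^{10}$ forces a $g\times g$ grid minor [CT21].

## 3 Extracting minors

In this section, we prove the reduction behind Theorems 1.1–1.3.

**Theorem 3.1.** *Let $p$ be matrix-symmetric of degree $d$ and volume $v$. Let $S$ have maximum degree $r$, and suppose that a pattern occurring in $p$ has an $S$-model of size at most $\rho$. If*
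$$v+2^{r-1}D\rho\le n,$$
*then $\operatorname{col}_{S,D}$ is a linear combination of $2(d+1)$ affine projections of $p$. Each affine form used contains at most one variable.*

**Corollary 3.2.** *Let $(p_n)$ be sublinear, with polynomial size in one of the following models: formulas, branching programs, circuits, or circuits of product depth $\Delta$. There are $c\ge1$ and $0<\gamma<1$ such that the following holds for every $S$ and all $n$ that are large in terms of $S$. If $S$ is a minor of a pattern occurring in $p_n$, and $D=\lfloor n^\gamma\rfloor$, then $\operatorname{col}_{S,D}$ has size at most $D^c$ in the same model.*

*Proof.* Let the volume be at most $n^{1-\varepsilon}$ with $\varepsilon\le1$. Take $\gamma=\varepsilon/2$ and $\rho=2n^{1-\varepsilon}$. The inequality in Theorem 3.1 holds for large $n$. In each model, the resulting linear combination has size polynomial in $n$, with an exponent independent of $S$. ∎

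### 3.1 The substitution

Write $p=\sum_F\alpha_F\hom_{F,n}$. Among the occurring patterns with an $S$-model of size at most $\rho$, let $F_0$ have the most vertices. Fix such a model in $F_0$.

For $u\in V(F_0)$, put $\Omega_u=Z_b\times[D]$ if $u\in V(R_b)$. If $u$ is outside the model, let $\Omega_u$ be a singleton. Introduce a variable $t_e$ for every $e\in E(S)$, and a variable $z_f$ for every edge $f$ of $F_0$ that is not a link. Parallel edges get different variables.

For every edge $f=uw$ of $F_0$, define a function $A_f$ on $\Omega_u\times\Omega_w$ as follows.

- If $f$ is an edge of a tree $R_b$, then $A_f(\omega,\omega')$ is $z_f$ when $\omega=\omega'$, and $0$ otherwise.
- If $f=e^*$ for $e=bb'$, with $u\in V(R_b)$ and $w\in V(R_{b'})$, then
$$A_f\bigl((g,i),(g',i')\bigr)=t_e\,(-1)^{g(e)+g'(e)}\,y^e_{i,i'}.$$
- Otherwise, $A_f$ is the constant function $z_f$.

Let $M$ have a row $(u,\omega)$ for every left vertex $u$ and every $\omega\in\Omega_u$, and likewise a column for every right vertex and each of its values. The block of $M$ at $(u,w)$ is the sum of the $A_f$ over all edges $f$ between $u$ and $w$.

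By Observation 2.2, $M$ has at most $v+2^{r-1}D\rho\le n$ rows, and the same bound holds for its columns. Pad it with zeros to an $n\times n$ matrix, and put $Q=p(M)$.

### 3.2 Parity and non-vanishing

**Lemma 3.3.** *In every monomial of $Q$, the exponents of all the variables $t_e$ have the same parity.*

*Proof.* Let $e\ne e'$ meet at $b$, and let $g_0\in Z_b$ be the indicator vector of $\{e,e'\}$. Map $(u,g,i)$ to $(u,g+g_0,i)$ for all $u\in V(R_b)$. This permutes the rows and the columns of $M$. It preserves every $A_f$, except that it negates $A_{e^*}$ and $A_{e'^*}$.

Since $p$ is matrix-symmetric, $Q$ is invariant under negating $t_e$ and $t_{e'}$ simultaneously. So their exponents have the same parity in every monomial. The lemma follows because $S$ is connected. ∎

**Lemma 3.4.** *The coefficient of $\prod_e t_e$ in $Q$ is $c(z)\cdot\operatorname{col}_{S,D}(y)$ for a non-zero polynomial $c\in\mathbb K[z]$.*

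*Proof.* A *morphism* $\varphi\colon F\to F_0$ maps vertices to vertices and edges to edges, preserving sides and incidence. Patterns have no isolated vertices, so the padding contributes nothing. Expanding the blocks gives
$$\hom_{F,n}(M)=\sum_{\varphi\colon F\to F_0}\ \sum_{(\omega_x)}\ \prod_{f=xx'\in E(F)}A_{\varphi(f)}(\omega_x,\omega_{x'}),\tag{2}$$
where $\omega_x$ ranges over $\Omega_{\varphi(x)}$ for each $x\in V(F)$. A morphism contributes to the coefficient of $\prod_et_e$ only if every link has exactly one preimage. Fix such a morphism $\varphi$.

*The inner sum.* Consider the subgraph of $F$ formed by the preimages of the vertices and edges of $R_b$. Call its connected components the *components over $b$*. In a non-zero term of (2), all vertices of a component $C$ have the same value $(g_C,i_C)$.

Let $E_C\subseteq E(b)$ consist of those $e$ for which the preimage of $e^*$ has an endpoint in $C$. The sets $E_C$ are disjoint and cover $E(b)$. Summing over $g_C$ produces the factor
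$$\sum_{g\in Z_b}(-1)^{\sum_{e\in E_C}g(e)}=\begin{cases}|Z_b|&\text{if }E_C=\emptyset\text{ or }E_C=E(b),\\0&\text{otherwise.}\end{cases}$$

Call $\varphi$ *coherent* if, for every $b$, some component $C_b$ over $b$ has $E_{C_b}=E(b)$. Only coherent morphisms contribute. For these, summing over the indices $i_{C_b}$ gives $\operatorname{col}_{S,D}(y)$, and each other index $i_C$ gives a factor $D$.

The inner sum in (2) is therefore $N_\varphi\, z^\varphi\operatorname{col}_{S,D}(y)\prod_et_e$. Here $N_\varphi$ is a positive integer, and $z^\varphi$ is the product of the $z_{\varphi(f)}$ over the edges $f$ not mapped to links. This proves the factorisation, with
$$c(z)=\sum_F\alpha_F\sum_{\varphi\colon F\to F_0\text{ coherent}}N_\varphi\, z^\varphi .$$

*Non-vanishing.* Consider the coefficient of $\prod_fz_f$ in $c$. It comes from the coherent morphisms $\varphi\colon F\to F_0$ that are bijective on edges, where $F$ occurs in $p$.

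For such a morphism, $C_b$ is connected and has at most $|E(R_b)|$ edges, hence at most $|V(R_b)|$ vertices. Spanning trees of the $C_b$, together with the preimages of the links, form an $S$-model of size at most $\rho$ in $F$. By the choice of $F_0$, we have $|V(F)|\le|V(F_0)|$.

As $F_0$ has no isolated vertices, $\varphi$ is surjective on vertices. Hence it is an isomorphism. The identity of $F_0$ is coherent, so the coefficient is $\alpha_{F_0}$ times a positive integer. It is non-zero in characteristic zero. ∎

*Proof of Theorem 3.1.* Since $\mathbb K$ is infinite, we can fix values for $z$ with $c(z)\ne0$. Choose $e_0\in E(S)$. Obtain $Q_+(\tau)$ and $Q_-(\tau)$ from $Q$ by setting $t_{e_0}=\tau$ and $t_{e_0}=-\tau$, respectively, and $t_e=\tau$ for all other $e$.

By Lemma 3.3, the polynomial $\frac12(Q_+-Q_-)$ collects the monomials in which every $t_e$ has an odd exponent. Its coefficient of $\tau^{|E(S)|}$ is therefore the coefficient of $\prod_et_e$ in $Q$. By Lemma 3.4, this is $c(z)\operatorname{col}_{S,D}$.

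The degree in $\tau$ is at most $d$, so interpolation expresses this coefficient as a linear combination of $d+1$ values of each of $Q_+$ and $Q_-$. Each value is an affine projection of $p$. Distinct links are not parallel, because $S$ is simple, so each matrix entry contains at most one variable $y^e_{i,i'}$. ∎

## 4 Lifting exponential lower bounds

We prove Theorem 1.1 in the following quantitative form.

**Theorem 4.1.** *There is an absolute constant $C$ with the following property. Let $0<\varepsilon<1$ and $m\ge2$. Let $p$ be matrix-symmetric of degree $d$ and volume at most $(1-\varepsilon)n$. If a pattern of treewidth at least $C\varepsilon^{-5}m^{20}$ occurs in $p$, then $\operatorname{perm}_m$ is a linear combination of $2(d+1)$ affine projections of $p$.*

We first recall the standard way of encoding a permutation in a grid.

**Lemma 4.2.** *For $m\ge2$, let $S$ be the $m\times m$ grid. Then $\operatorname{perm}_m$ is obtained from $\operatorname{col}_{S,m^2}$ by substituting variables, zeros and ones.*

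*Proof.* Regard the values as pairs $(a,a')\in[m]^2$. Allow the value $(a,a')$ at the vertex $(i,j)$ when either $a=a'$ and $i=j$, or $a\ne a'$ and $i\ne j$.

Give an edge weight $0$ if an endpoint has a value that is not allowed. Also give weight $0$ to an edge within a row whose endpoints differ in the first coordinate, and to an edge within a column whose endpoints differ in the second. All other weights are $1$, with one exception for each $i$: a fixed edge of row $i$ at $(i,i)$ has weight $x_{i,a}$, where $a$ is the common first coordinate.

The surviving assignments are $(i,j)\mapsto(\sigma(i),\sigma(j))$ for permutations $\sigma$. Each has weight $\prod_ix_{i,\sigma(i)}$. ∎

*Proof of Theorem 4.1.* Put $q=\lceil4m/\sqrt\varepsilon\rceil$, so that $mq\le5m^2/\sqrt\varepsilon$. With $C=5^{10}C_0$, the pattern has an $mq\times mq$ grid minor. This grid contains $q^2$ disjoint $m\times m$ grids.

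The pattern has at most $2n$ vertices, so one of these small grids has a model of size
$$\rho\le 2n/q^2\le\varepsilon n/(8m^2).$$
Apply Theorem 3.1 with $r\le4$ and $D=m^2$, and then Lemma 4.2. ∎

*Proof of Theorem 1.1.* We may assume $\delta\le1$. Put $k=\lceil n^{\delta/2}\rceil$. For large $n$, we have $n\ge2k+1$ and $n^k<2^{n^\delta}$. By Theorem 2.1(1), some pattern occurring in $p_n$ has treewidth at least $k$. Theorem 4.1 gives $\mathsf{VNP}$-hardness. In particular, $(p_n)\in\mathsf{VP}$ implies $\mathsf{VP}=\mathsf{VNP}$.

Conversely, let $F_n$ be the $g\times g$ grid for $g=\lfloor\sqrt n/2\rfloor$. The polynomial $\hom_{F_n,n}$ has degree at most $n/2$. The family lies in $\mathsf{VNP}$, being a sum over all maps of an efficiently computable monomial.

Since $F_n$ has treewidth $g$, Theorem 2.1(2) and Observation 2.2 show that the family needs orbit size at least $\binom n{g+1}\ge2^{n^{1/3}}$ for large $n$. If $\mathsf{VP}=\mathsf{VNP}$, it lies in $\mathsf{VP}$. ∎

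We give two applications. Let $\operatorname{sub}_{F,n}$ be the sum, over all side-respecting copies of $F$ in $K_{n,n}$, of the product of their edge variables.

**Corollary 4.3.** *Let $\varepsilon,\delta>0$. For large $n$, let $\mathcal P_n$ be any set of simple patterns that all have the same number of vertices, at most $(1-\varepsilon)n$ on each side. If some member of $\mathcal P_n$ has a matching of size $n^\delta$, then $\sum_{F\in\mathcal P_n}\operatorname{sub}_{F,n}$ is $\mathsf{VNP}$-hard.*

*Proof.* We use the sign argument of [CDM17]. By (1), all contributions to a given pattern have the same sign. So every quotient of every $F\in\mathcal P_n$ occurs. A matching of size $j^2$ can be folded onto $K_{j,j}$, which has treewidth $j$. Apply Theorem 4.1. ∎

**Corollary 4.4.** *There is $\eta>0$ such that the following holds for large $n$. Suppose that $\operatorname{perm}_n$ lies in the linear span of the matrix-symmetric polynomials with general circuits of size at most $s$. Then $\operatorname{perm}_m$ has circuits of size $(sn)^{O(1)}$ for all $m\le n^\eta$.*

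*Proof.* Put $j=\lfloor\sqrt{n/2}\rfloor$ and $d=j^2$, and let $J$ be the all-ones matrix. For matrix-symmetric $q$, let $q^\flat$ be the degree-$d$ component of $q(J+X)$. The map $q\mapsto q^\flat$ is linear and preserves matrix symmetry.

The polynomial $\operatorname{perm}_n^\flat$ is $(n-d)!$ times the subgraph polynomial of a matching of size $d$. As in Corollary 4.3, $K_{j,j}$ occurs in it. By linearity, $K_{j,j}$ occurs in $q^\flat$ for some matrix-symmetric $q$ with a circuit of size at most $s$.

By homogenisation, $q^\flat$ has circuits of size $(sn)^{O(1)}$. Its volume is at most $n/2$, so Theorem 4.1 applies. ∎

This span is finite-dimensional and hence Zariski closed. So the conclusion also holds if the permanent is a limit of matrix-symmetric polynomials with circuits of size $s$.

## 5 Lifting constant-depth lower bounds

We prove Theorem 1.2. Let $\operatorname{IMM}_{N,\ell}$ be the $(1,1)$ entry of a product of $\ell$ generic $N\times N$ matrices.

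**Theorem 5.1** (Limaye, Srinivasan and Tavenas [LST21]). *Fix $\Delta\ge1$.*

1. *There are $a_\Delta>0$ and $\mu_\Delta\ge2^{-O(\Delta)}$ such that, for every sufficiently large fixed $\ell$ and all large $N$, circuits of product depth $\Delta$ for $\operatorname{IMM}_{N,\ell}$ have size at least $N^{a_\Delta\ell^{\mu_\Delta}}$.*
2. *A homogeneous polynomial of degree $\ell$ with a circuit of product depth $\Delta$ and size $s$ has a homogeneous circuit of product depth $2\Delta$ and size $O_\ell(s^{b})$, where $b$ is independent of $\ell$.*

In the other direction, splitting the product recursively into $k$ parts gives the following for fixed $k,H$ and large $N$:

> $(\dagger)$ $\operatorname{IMM}_{N,k^H}$ has a homogeneous circuit of product depth $H$, product fan-in $k$, and size at most $N^{k+2}$.

### 5.1 Rich graphs

We use a notion from [DDPS26, Appendix B.3]. A graph is *$(1,k)$-rich* if some component has more than $k$ vertices. For $h\ge2$, it is *$(h,k)$-rich* if some component contains $k+1$ disjoint connected $(h-1,k)$-rich subgraphs.

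It is shown there that the path on $(k+1)^h$ vertices is $(h,k)$-rich, and that every $(h,k)$-rich graph has an $(h,k)$-rich tree with exactly $(k+1)^h$ vertices as a minor. It is also shown that richness forces large forestwidth. We need the converse.

**Lemma 5.2.** *If $F$ is not $(h,k)$-rich, then $\operatorname{fw}_h(F)<hk(k+1)^h$.*

*Proof.* Put $\ell=(k+1)^h$. The graph $F$ has no path on $\ell$ vertices. A depth-first search therefore gives $F$, and each of its subgraphs, a tree decomposition with bags of size at most $\ell$.

For any family of connected subgraphs, either $k+1$ members are disjoint or $k$ bags together meet all members [RS86, (8.7)].

We show by induction on $j$ that a subgraph which is not $(j,k)$-rich has a decomposition of depth at most $j$, with an empty root bag and bags of size at most $jk\ell$. For $j=1$, use one bag per component.

For $j\ge2$, each component $C$ has a set $U$ of at most $k\ell$ vertices such that $C-U$ is not $(j-1,k)$-rich. Decompose $C-U$ by induction and add $U$ to every bag, including the root bag. Join these decompositions below a new empty root. ∎

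**Lemma 5.3.** *Let $S$ be an $(h,k)$-rich tree with $(k+1)^h$ vertices. Let $f$ have a circuit of size $s$, product depth at most $h$, and product fan-in at most $k$. Then $f$ is an affine projection of $\operatorname{col}_{S,D}$ whenever $D\ge s^h$.*

*Proof.* Every $(j,k)$-rich graph has at least $(k+1)^j$ vertices. So at each level, the subgraphs witnessing the richness of $S$ partition its vertices. We may thus identify $V(S)$ with $\{0,\dots,k\}^h$ so that the words with any given prefix induce a connected subgraph.

Let $j\ge1$. A constant, or a scalar multiple of a gate of product depth at most $j$, can be written as $\sum_{a\in[s]}\prod_{i=0}^kf_{a,i}$. Here $f_{a,0}=1$, and each other factor is a constant or a scalar multiple of a gate of product depth at most $j-1$. Expanding $h$ times gives
$$f=\sum_{(a_\sigma)}\ \prod_{w\in\{0,\dots,k\}^h}L_w\bigl((a_\sigma)_{\sigma\prec w}\bigr).$$
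There is one index $a_\sigma\in[s]$ for every word $\sigma$ of length less than $h$, and $\sigma\prec w$ means that $\sigma$ is a proper prefix of $w$. The values of $L_w$ are affine forms, and $L_{0^h}=1$.

Root $S$ at $0^h$. Let the value of a vertex $w$ be a tuple in $[s]^h$, indexed by its proper prefixes. Consider the edge from $w$ to its parent. If the two tuples agree on all common prefixes, give it the weight $L_w$, evaluated at the tuple of $w$. Otherwise, give it weight $0$. Values in $[D]$ that encode no tuple also get weight $0$.

By connectivity, the consistent assignments correspond bijectively to the families $(a_\sigma)$. Hence this substitution yields $f$. ∎

### 5.2 Proof of Theorem 1.2

Corollary 3.2 and Lemma 5.3 give constants $c'$ and $0<\gamma<1$, independent of $h$ and $k$, with the following property.

> $(\ast)$ Fix $h,k$, let $n$ be large, and put $D=\lfloor n^\gamma\rfloor$. Suppose that an $(h,k)$-rich pattern occurs in $p_n$. Then every circuit of product depth $h$, product fan-in at most $k$, and size $s\le D^{1/h}$ has an equivalent circuit of product depth $\Delta$ and size at most $D^{c'}$.

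*First assertion.* Put $h=\lceil2/\mu_\Delta\rceil$, and fix a large $k$. Suppose that $(h,k)$-rich patterns occur in $p_n$ for infinitely many $n$. For such $n$, put $N=\lfloor D^{1/(h(k+2))}\rfloor$.

By $(\dagger)$ and $(\ast)$, the polynomial $\operatorname{IMM}_{N,k^h}$ has circuits of product depth $\Delta$ and size $D^{c'}$. By Theorem 5.1(1), for large $n$ it needs size
$$N^{a_\Delta k^2}\ge D^{a_\Delta k^2/(2h(k+2))}.$$
This is a contradiction once $k$ is large enough.

So there is $k$ such that, for all large $n$, no pattern occurring in $p_n$ is $(h,k)$-rich. Lemma 5.2 and Theorem 2.1(1) give $(p_n)\in\mathsf{symVAC}^0_h$.

*Second assertion.* Put $h=2\Delta+1$, and suppose that the assertion fails. By Lemma 5.2 and Theorem 2.1(1), for every $k$, an $(h,k)$-rich pattern occurs in $p_n$ for *all* large $n$. So $(\ast)$ is available for every large $D$, in particular for $D=s^h$.

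Fix $\ell$, and consider a homogeneous circuit of degree at most $\ell$ and large size $s$. After absorbing constants into the sum gates, its product fan-in is at most $\ell$.

Take a product gate of product depth $2\Delta+1$. Apply $(\ast)$ with $k=\ell$ to its subcircuit, and then Theorem 5.1(2). This gives an equivalent homogeneous circuit of product depth $2\Delta$. Replacing all such gates lowers the product depth of the whole circuit by one, provided it exceeded $2\Delta$. The new size is at most $s^{c''}$, where $c''\ge1$ is independent of $\ell$.

Now choose $H\ge2\Delta$ with $H\mu_{2\Delta}\ge2$. Apply this step at most $H$ times to the circuit $(\dagger)$, with $\ell=k^H$. For every fixed $k$ and all large $N$, we obtain a circuit for $\operatorname{IMM}_{N,k^H}$ of product depth $2\Delta$ and size at most $N^{(k+2)(c'')^H}$.

Theorem 5.1(1) requires size at least $N^{a_{2\Delta}k^2}$. For large $k$, this is a contradiction. ∎

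## 6 Formulas, branching programs and circuits

We prove Theorem 1.3. In each row of the table, the graph parameter is unbounded on the graphs $O_k$. Conversely, every graph on which the parameter is large enough contains $O_k$ as a minor. For treedepth this follows from depth-first search. For pathwidth and treewidth it is due to Robertson and Seymour [RS83, RS86].

*Proof of Theorem 1.3.* Suppose that the first condition fails for a sublinear family $(p_n)$. By Theorem 2.1(3), for every bound there are infinitely many $n$ for which a pattern exceeding this bound occurs in $p_n$. So, for every $k$, the graph $O_k$ is a minor of an occurring pattern for infinitely many $n$.

Corollary 3.2 gives one constant $c$ such that, for every $k$, the polynomial $\operatorname{col}_{O_k,D}$ has size at most $D^c$ for infinitely many $D$. Thus the second condition fails.

Conversely, suppose that the second condition fails for some $c$. Choose $n_2<n_3<\cdots$ such that $n_k\ge|E(O_k)|^2$ and $\operatorname{col}_{O_k,n_k}$ has size at most $n_k^c$. The graph $O_k$ is bipartite. Put $p_{n_k}=\hom_{O_k,n_k}$, and $p_n=0$ for all other $n$.

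Identifying variables turns $\operatorname{col}_{O_k,n_k}$ into $p_{n_k}$, so $(p_n)$ lies in the general class. Its degree is at most $\sqrt n$, so it is sublinear. By Observation 2.2 and Theorem 2.1(3), it is not in the symmetric class. ∎

## 7 Graph motif parameters

On simple graphs, edge weights are unavailable. We replace them by vertex multiplicities, and we choose the extremal pattern to have few edges instead of many vertices.

**Theorem 7.1.** *Let $f=\sum_F\alpha_F\hom(F,\cdot)$ be a motif parameter of order $s$. Let $S$ have maximum degree $r$ and be a minor of some $F$ with $\alpha_F\ne0$. For every $D$, there are rationals $\lambda_j$ and graphs $G_j(y)$ such that*
$$\operatorname{col}_{S,D}(y)=\sum_{j=1}^{2(s+1)}\lambda_j\,f(G_j(y))$$
*for all $0/1$ inputs $y$. Each $G_j(y)$ has at most $s+2^{r-1}Ds^2$ vertices, and each of its adjacencies is a constant or a variable of $y$.*

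*Proof.* Take an $S$-model $R$ in a graph with non-zero coefficient. Prune it so that every leaf of every tree $R_b$ is an endpoint of a link. Let $\rho$ be its size. Among the graphs with non-zero coefficient that contain $R$ as a subgraph, let $F_0$ have the fewest edges. Fix a copy of $R$ in $F_0$, and an edge $e_0\in E(S)$.

*The graphs.* For $\sigma\in\mathbb F_2$ and non-negative integers $\tau$ and $m_u$, define a graph $H_\sigma$ as follows. Replace each $u\in V(R_b)$ by the copies $Z_b\times[D]\times[\tau]$, and each $u\notin V(R)$ by $m_u$ copies. Then treat the edges of $F_0$ as follows.

- Along an edge of a tree $R_b$, join copies with the same $(g,i)$.
- Along a link $e^*$, join $(g,i,\cdot)$ and $(g',i',\cdot)$ if $y^e_{i,i'}=1$ and $g(e)+g'(e)=\sigma\cdot[e=e_0]$.
- Along any other edge, join all copies.

Then
$$\hom(F,H_\sigma)=\sum_{\varphi\colon F\to F_0}\tau^{a(\varphi)}\,m^\varphi\,W_\sigma(\varphi).$$
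Here $a(\varphi)$ is the number of vertices mapped into $R$, and $m^\varphi$ is the product of the $m_{\varphi(x)}$ over the other vertices $x$. The number $W_\sigma(\varphi)$ counts the assignments of values $(g_C,i_C)$ to the components over all $b$ that satisfy the link conditions.

*Claim.* If $W_0(\varphi)\ne W_1(\varphi)$, then for every $b$ some component over $b$ meets a preimage of every link at $b$.

This is the usual twisting argument [CFI92]. If $e$ and $e'$ meet at $b'$, adding the indicator vector of $\{e,e'\}$ to $g_C$ for all components $C$ over $b'$ moves the twist from $e$ to $e'$. So $W_1(\varphi)$ does not depend on $e_0$.

Suppose now that every component $C$ over $b$ misses the preimages of some link $e_C^*$ at $b$. We may assume $e_0\in E(b)$. Add the indicator vector of $\{e_0,e_C\}$ to $g_C$ whenever $e_C\ne e_0$. This flips exactly the conditions belonging to $e_0$, so $W_0(\varphi)=W_1(\varphi)$. The claim follows.

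*The lowest coefficient.* By pruning, a component as in the claim maps onto all of $R_b$. Hence $W_0(\varphi)\ne W_1(\varphi)$ implies $a(\varphi)\ge\rho$. If equality holds, then every vertex of $R$ has exactly one preimage, and so does every edge of $R$, as $F$ is simple. Call $\varphi$ *exact* if it has these unique preimages.

For exact $\varphi$, the conditions on the $g_C$ form a linear system whose equations sum to $0=\sigma$. So $W_1(\varphi)=0$ and $W_0(\varphi)=N\operatorname{col}_{S,D}(y)$, for an integer $N\ge1$ depending only on $S$. The coefficient of $\tau^\rho$ in $f(H_0)-f(H_1)$ is therefore $c(m)\operatorname{col}_{S,D}(y)$, where
$$c(m)=N\sum_F\alpha_F\sum_{\varphi\colon F\to F_0\text{ exact}}m^\varphi.$$

*Non-vanishing.* The coefficient of $\prod_um_u$ comes from exact maps that are bijective on vertices. Such a map identifies $F$ with a spanning subgraph of $F_0$ containing $R$. If $\alpha_F\ne0$, the choice of $F_0$ makes it an isomorphism. So this coefficient is a positive multiple of $\alpha_{F_0}$.

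The polynomial $c$ is thus non-zero and has total degree at most $s$. Such a polynomial is non-zero at some point with non-negative integer coordinates summing to at most $s$. Fix this point $m$, and interpolate at $\tau=0,\dots,s$. ∎

*Proof of Theorem 1.4.* Homomorphism counts from graphs of treewidth at most $k$ agree on graphs that the $k$-dimensional Weisfeiler–Leman algorithm does not distinguish [Dvo10]. So $f_s$ has a term of treewidth at least $s^\delta$, and this term has an $m\times m$ grid minor with $m=s^{\Omega(1)}$.

Theorem 7.1 and Lemma 4.2 express the permanent of an $m\times m$ zero-one matrix through $2(s+1)$ values of $f_s$ on graphs of polynomial size. The $\lambda_j$ are interpolation coefficients divided by a single non-zero constant. Evaluating at the all-ones input $y$ expresses this constant through values of $f_s$, so it has polynomial bit length.

Hence the zero-one permanent has Boolean circuits of polynomial size. It is $\#\mathsf P$-complete [Val79b]. ∎
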